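\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
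\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\PC}{\operatorname{PC}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Adelic general orbits of endomorphisms]
{Adelic general orbits of postcritically bounded endomorphisms of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polarized, or more generally int-amplified, endomorphism of a projective variety $X$. The adelic Zariski dense orbit conjecture of J.~Xie predicts that all points in some non-empty adelic open subset of $X$ have Zariski dense orbit. We prove this in every dimension, with no assumption on the singularities of $X$, when the forward images of the critical locus have bounded degree. This covers all postcritically finite polarized endomorphisms.

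It suffices, in fact, that one good reduction of $f$ has one smooth periodic point which is not postcritical. The conjecture for an arbitrary int-amplified endomorphism is thus reduced to a question over finite fields, which we leave open.

The proof uses the irreducibility of normal degenerations of int-amplified endomorphisms. One of our examples answers a question of Meng and Zhang on terminal rationally connected varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of finite transcendence degree over $\Q$; the main case is $k=\overline{\Q}$. Varieties are irreducible and reduced. A surjective endomorphism $f$ of a projective variety $X$ is {\it int-amplified} if $f^*H-H$ is ample for some ample Cartier divisor $H$ (cf.~\cite{Me}). This includes the {\it polarized} case, where $f^*H\sim qH$ with $q>1$. Such an $f$ is finite.

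Meng and Zhang \cite{MZ} decomposed polarized endomorphisms of mildly singular varieties by an equivariant minimal model program. They also showed that the polarized property descends along equivariant dominant rational maps. In particular, a polarized $f$ has no non-constant invariant rational function, and S.-W.~Zhang \cite{Zh06} conjectured that it has a Zariski dense orbit. The difficulty is that the countable set $X(k)$ might be covered by the proper preperiodic subvarieties, whose degrees are in general unbounded.

Xie \cite{Xi} proposed a stronger statement, in terms of his {\it adelic topology} on $X(k)$; see Definition \ref{def-adelic}. Finitely many non-empty adelic open sets always meet. So a property which holds on such a set can be combined with any other property of the same kind, which is not true of a mere existence statement. For our endomorphisms, his conjecture reads as follows.

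\begin{conjecture}\label{conj}(cf.~\cite[\S 1.3]{Xi})
Let $f$ be an int-amplified endomorphism of a projective variety $X$ over $k$. Then there is a non-empty adelic open subset of $X(k)$ all of whose points have Zariski dense $f$-orbit.
\end{conjecture}

It is proved in \cite{Xi} for smooth surfaces, for abelian varieties and, jointly with Tucker, for $(\PP^1)^n$. The local method of Amerik, Bogomolov and Rovinsky \cite{ABR} works in any dimension, but it needs a periodic point with multiplicatively independent multipliers, and there may be none.

Denote by $\Crit(f)$ the closed set of points at which $f$ is not \'etale, and by
$$\PC(f):=\bigcup_{m\ge 1}f^m(\Crit(f))$$
the {\it postcritical set}; we do not take its closure. We say that $f$ is {\it postcritically finite} if every irreducible component $C$ of $\Crit(f)$ is preperiodic. We say that $f$ is {\it postcritically bounded} if, for every such $C$, the degrees of the subvarieties $f^m(C)$ with respect to a fixed ample divisor are bounded independently of $m$.

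The main theorem has no restriction on the dimension, the singularities or the multipliers.

\begin{theorem}\label{thm-main}
Let $f$ be a postcritically bounded int-amplified endomorphism of a projective variety $X$ over $k$. Then Conjecture \ref{conj} holds for $f$. Precisely, there is a non-empty adelic open set $\mathcal{A}\subseteq X(k)$ such that, for every $x\in\mathcal{A}$ and every Zariski closed subset $V\subsetneq X$, we have $f^m(x)\in V$ for only finitely many $m\ge 0$.
\end{theorem}

It is deduced from a criterion involving a single prime. We refer to Definition \ref{def-good} for good reductions.

\begin{theorem}\label{thm-crit}
Let $f$ be an int-amplified endomorphism of a projective variety $X$ over $k$. Suppose that some good reduction $(X_0,f_0)$ over $\overline{\F}_p$ has a periodic point which is a smooth point of $X_0$ and does not lie in $\PC(f_0)$. Then the conclusion of Theorem \ref{thm-main} holds for $f$.
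\end{theorem}

\begin{corollary}\label{cor-main}
Conjecture \ref{conj} holds for the following endomorphisms.
\begin{itemize}
\item[(1)] Postcritically finite int-amplified endomorphisms; in particular, postcritically finite endomorphisms of $\PP^n$ of degree greater than one.
\item[(2)] Symmetric powers on $\PP^n=(\PP^1)^n/S_n$ of an arbitrary endomorphism of $\PP^1$ of degree greater than one.
\item[(3)] Finite products of endomorphisms in (1) and (2).
\item[(4)] Endomorphisms $[F_0:\cdots:F_n]$ of $\PP^n$ over $\overline{\Q}$, given by forms of degree $q>1$ with integral coefficients in a number field, such that $F_i\equiv x_i^q$ for all $i$ modulo some prime ideal not dividing $q$.
\end{itemize}
\end{corollary}

Case (3) contains the int-amplified endomorphisms of abelian varieties and the split maps of $(\PP^1)^n$ with factors of degree at least two, which are treated by separate arguments in \cite{Xi}. Case (1) contains the endomorphisms which Koch \cite{Ko} constructed from Teichm\"uller theory. No classification of periodic subvarieties is used. The main geometric input is the next result, which has no hypothesis on the critical locus.

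\begin{proposition}\label{prop-irr}
Let $O$ be a complete discrete valuation ring with algebraically closed residue field. Let $\cY$ be a normal integral scheme, flat and projective over $O$. Let $g$ be a surjective $O$-endomorphism of $\cY$ such that $g^*H-H$ is ample for some ample Cartier divisor $H$ on $\cY$. Then the special fibre of $\cY$ is irreducible.
\end{proposition}

We indicate the proof of Theorem \ref{thm-crit}. The set $\mathcal{A}$ is defined by conditions on two $p$-adic conjugates of $x$, both in the residue disc of the given periodic point. The first condition forces the orbit closure $Z$ to contain one of finitely many periodic points $z$, chosen in advance. The iterated preimages of $z$ in $Z$ have bounded ramification, and by Proposition \ref{prop-irr} their reductions are dense in the special fibre of the normalized model of $Z$. It follows that every point of $Z$ in the disc is close to a smooth formal hypersurface, with a bound that is {\it independent of the degree of $Z$}. The second condition says that $x$ is too ramified for this.

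\begin{remark}
The idea of constraining an invariant subvariety through the fixed points on it, and then choosing a $p$-adic point over a larger field, is taken from Xie's treatment of invariant curves on surfaces \cite{Xi}. It is also in the spirit of Maulik and Poonen \cite{MP}. Working in the residue disc of an \'etale periodic point goes back to Bell, Ghioca and Tucker \cite{BGT} and to Amerik \cite{Am}. Dense sets of iterated preimages with controlled ramification are used for a different purpose in \cite{JSX}.
\end{remark}

We do not prove Conjecture \ref{conj} in full. Every int-amplified endomorphism over $k$ has good reductions in infinitely many characteristics. So by Theorem \ref{thm-crit}, the full conjecture would follow from a positive answer to the question below.

\begin{question}
Let $f_0$ be an int-amplified endomorphism of degree prime to $p$ of a projective variety over $\overline{\F}_p$. Is there always a smooth periodic point outside $\PC(f_0)$?
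\end{question}

Finally, \cite[Question 1.13]{MZ} asks whether some power of a polarized endomorphism of a rationally connected $\Q$-factorial terminal variety $X$ acts on $\N^1(X)$ as a scalar. This is true when $\dim(X)\le 3$ by \cite[Theorem 1.2]{Zh10}. Example \ref{ex-terminal}, which is postcritically bounded, shows that it fails in every dimension at least four.

\section{Preliminary results}

\begin{definition}\label{def-adelic}(cf.~\cite{Xi})
Let $X$ be a variety over $k$, defined over a finitely generated subfield $K$ with $\overline{K}=k$. Let $\tau:K\to\C_p$ be an embedding, and let $U$ be an open subset of the resulting $p$-adic space $X(\C_p)$. Set
$$X_K(\tau,U):=\{x\in X(k)\,|\,\bar\tau(x)\in U \text{ for some extension } \bar\tau:k\to\C_p \text{ of }\tau\}.$$
We need only two facts on the adelic topology, both from \cite{Xi}. First, $X_K(\tau,U)$ is adelic open, and it is non-empty if $U$ is non-empty. Second, finitely many non-empty adelic open subsets of $X(k)$ have non-empty intersection.
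\end{definition}

\begin{definition}\label{def-good}
Let $(X,f)$ be defined over $K$ as above, and let $\tau$ embed $K$ in a finite extension of $\Q_p$ with ring of integers $O$. Suppose that $(X,f)$ extends to an $O$-endomorphism, still called $f$, of a flat projective $O$-scheme $\cX$ such that:
\begin{itemize}
\item[(i)] the special fibre of $\cX$ is geometrically integral, and
\item[(ii)] $f^*\cH-\cH$ is ample for some ample Cartier divisor $\cH$ on $\cX$.
\end{itemize}
Then the geometric special fibre $(X_0,f_0)$ is called a {\it good reduction} of $(X,f)$. By the fibrewise criterion, $f$ is \'etale at a point of $X_0$ if and only if $f_0$ is.
\end{definition}

If $g^*H-H$ is ample, then so is $(g^m)^*H-H$ for every $m\ge1$. In particular no curve is fixed pointwise by $g^m$, so $g^m$ has finitely many fixed points. The next lemma is standard (cf.~\cite{Me}). We give the proof since we need it in positive characteristic.

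\begin{lemma}\label{lem-count}
Let $g$ be an int-amplified endomorphism of degree $\delta$ of a projective variety $Y$ over an algebraically closed field. Let $V\subsetneq Y$ be a closed subvariety.
\begin{itemize}
\item[(1)] If $g(V)=V$, then $\deg (g|_V)<\delta$.
\item[(2)] For every closed point $y\in Y$, we have $\#(g^{-m}(y)\cap V)=o(\delta^m)$ as $m\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $e:=\dim(Y)$ and $r:=\dim(V)$. Take $H$ very ample and a rational number $c>1$ such that $g^*H-cH$ is ample. Set $H_m:=(g^m)^*H$. Then $H_m-c^mH$ is nef. For some $a>0$, the variety $V$ is an irreducible component of a proper intersection of $e-r$ members of $|aH|$. Hence
$$H_m^r\cdot V\le a^{e-r}H_m^r\cdot H^{e-r}\le a^{e-r}c^{-m(e-r)}H_m^e=o(\delta^m).$$
In (1), the left hand side equals $(\deg g|_V)^m\,H^r\cdot V$, and the assertion follows.

For (2), pull back to $V$, via $g^m$, the hyperplane sections through $y$. The base locus of this linear system is the finite set $g^{-m}(y)\cap V$. So $r$ general members meet in a finite set containing it, and $\#(g^{-m}(y)\cap V)\le H_m^r\cdot V$.
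\end{proof}

We use the following three known results. For a $p$-adic field $F$, denote by $O_F$ its valuation ring, and by $O_F\langle u\rangle$ the ring of power series in $u=(u_1,\dots,u_n)$ whose coefficients lie in $O_F$ and tend to zero.

\begin{theorem}\label{thm-fak}(cf.~\cite[Theorem 5.1]{Fa})
The periodic points of an int-amplified endomorphism of a projective variety over an algebraically closed field are Zariski dense.
\end{theorem}

\begin{theorem}\label{thm-poonen}(cf.~\cite[Theorem 1]{Po})
Let $F$ be a complete subfield of $\C_p$, and let $h\in O_F\langle u\rangle^n$ satisfy $h(u)\equiv u \pmod{p^2}$. Then there is $\Theta\in O_F\langle u,T\rangle^n$ such that $\Theta(u,m)=h^m(u)$ for all integers $m\ge0$.
\end{theorem}

\begin{theorem}\label{thm-red}(cf.~\cite[Theorem 2.1$'$]{BLR}, \cite[Lemma 2.13]{dJ})
Let $F$ be a complete discretely valued field of characteristic zero with algebraically closed residue field. Let $\cZ$ be a flat projective $O_F$-scheme with geometrically integral generic fibre. Then there is a finite extension $N_0$ of $F$ such that, for every finite extension $N$ of $N_0$, the normalization of $\cZ\otimes O_N$ has reduced special fibre.
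\end{theorem}

We also recall Mumford's intersection numbers \cite{Mu}. Let $R$ be a two-dimensional normal excellent local domain. By \cite{Li}, $\Spec R$ has a resolution, which we may take not to be an isomorphism. Each Weil divisor $A$ on $\Spec R$ has a unique lift to a $\Q$-divisor $\tilde A$ on the resolution which is orthogonal to all exceptional curves. If $A$ and $B$ have no common component, then $(A\cdot B)_R\in\Q$ is the degree of $\tilde A\cdot\tilde B$ over the residue field of $R$.

\begin{lemma}\label{lem-mumford}
Let $A$ and $B$ be distinct prime divisors on $\Spec R$.
\begin{itemize}
\item[(1)] $(A\cdot B)_R>0$.
\item[(2)] Let $R'$ be another such ring, and let $g:\Spec R'\to\Spec R$ be finite and surjective, of degree $\delta$ and of residue degree $\delta_0$ at the closed point. Then $\delta_0\,(g^*A\cdot g^*B)_{R'}=\delta\,(A\cdot B)_R$.
\end{itemize}
\end{lemma}

\begin{proof}
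The exceptional locus is connected and negative definite. So every exceptional curve has a positive coefficient in $\tilde A$. Intersecting $\tilde A$ with the strict transform of $B$ gives (1).

For (2), choose a resolution of $\Spec R'$ which maps to that of $\Spec R$. The pullbacks of $\tilde A$ and $\tilde B$ are orthogonal to all exceptional curves, so they are the lifts of $g^*A$ and $g^*B$. Now apply the projection formula.
\end{proof}

\section{Degenerations of int-amplified endomorphisms}

\begin{proof}[Proof of Proposition \ref{prop-irr}]
Let $Y_0$ be the special fibre. It has pure dimension $e:=\dim(\cY)-1$, and it is connected since $O$ is complete. The morphism $g$ is finite since $g^*H$ is ample. Suppose that $Y_0$ is reducible.

We claim that two distinct components $E$ and $E'$ of $Y_0$ meet in dimension $e-1$. Otherwise, let $\eta$ be a generic point of the intersection of one component with the union of the others. Then the completion of $\cO_{\cY,\eta}$ is a normal local domain of dimension at least three, and its quotient by a uniformizer of $O$ has disconnected punctured spectrum. This contradicts Grothendieck's connectedness theorem \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}. So the claim holds. Let $V$ be a component of $E\cap E'$ of dimension $e-1$.

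The morphism $g$ permutes the components of $Y_0$. After iteration we may assume that it fixes each of them. Since $\cY$ is normal, the going-down theorem shows that every component of the preimage of an irreducible closed set dominates that set. Hence $g^{-1}(E)=E$ and $g^{-1}(E')=E'$. So $g$ permutes the $(e-1)$-dimensional components of $E\cap E'$, and after another iteration we get $g^{-1}(V)=V$ in the same way.

Set $\delta:=\deg g$. Since $g$ is an $O$-morphism, $g^*Y_0=Y_0$ as divisors. Therefore
$$g^*E=E,\qquad g^*E'=E',\qquad \deg(g|_E)=\delta.$$
Let $R$ be the local ring of $\cY$ at the generic point of $V$. Then $g$ induces a finite endomorphism of $\Spec R$ of degree $\delta$ and residue degree $\deg(g|_V)$. By Lemma \ref{lem-mumford},
$$\deg(g|_V)\,(E\cdot E')_R=\delta\,(E\cdot E')_R>0.$$
Thus $\deg(g|_V)=\deg(g|_E)$. Since $g|_E$ is int-amplified, this contradicts Lemma \ref{lem-count}(1).
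\end{proof}

\section{Invariant subvarieties through a residue disc}\label{sec-disc}

In this section we assume the hypothesis of Theorem \ref{thm-crit}, with $n:=\dim(X)>0$. Let $F\subseteq\C_p$ be the completion of the maximal unramified extension of the $p$-adic field in Definition \ref{def-good}, let $\varpi$ be a uniformizer of $F$, and let $\overline F$ be the algebraic closure of $F$ in $\C_p$. We regard $\cX$ as an $O_F$-scheme with generic fibre $X$. All finite extensions of $F$ have residue field $\overline{\F}_p$.

Let $z_0\in X_0$ be the given periodic point. Since $z_0\notin\PC(f_0)$, we have:
\begin{equation}\label{eq-etale}
f^m:\cX\to\cX \text{ is \'etale at every point of } f^{-m}(z_0), \text{ for all } m\ge1.
\end{equation}
This condition passes to iterates, so we may assume $f(z_0)=z_0$. Write
$$\widehat{\cO}_{\cX,z_0}=O_F[[t_1,\dots,t_n]].$$
The coordinates $t=(t_1,\dots,t_n)$ identify the set $D\subseteq X(\C_p)$ of points reducing to $z_0$ with the open unit polydisc. Set
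$$U_1:=\{x\in D\,|\, |t_i(x)|\le|\varpi| \text{ for all } i\}.$$

In the coordinates $u=t/\varpi$, the map $f|_{U_1}$ is given by some $h\in O_F\langle u\rangle^n$. Its reduction modulo $\varpi$ is an invertible affine map over $\overline{\F}_p$, and hence has finite order. Moreover, $h\equiv\id\pmod{\varpi^j}$ with $j\ge1$ implies $h^p\equiv\id\pmod{\varpi^{j+1}}$. So after a further iteration we may, and do, assume
\begin{equation}\label{eq-id}
h\equiv\id\pmod{p^2}.
\end{equation}

Let $Z\subseteq X_{\overline F}$ be a closed subvariety with $f(Z)=Z$. Take a finite extension $N$ of $F$ over which $Z$ is defined. Let $\cZ$ be the closure of $Z$ in $\cX_N:=\cX\otimes O_N$, let $\cY$ be the normalization of $\cZ$, and let $\nu:\cY\to\cX_N$ be the induced finite morphism. Then $f$ lifts to a surjective endomorphism $g$ of $\cY$, and $g^*H-H$ is ample for $H:=\nu^*\cH$. By Theorem \ref{thm-red} and Proposition \ref{prop-irr}, the special fibre $Y_0$ of $\cY$ is {\it integral} once $N$ is large enough. We then call $(\cY,g,\nu)$ a {\it model} of $Z$. The field $N$ depends on $Z$, and may be enlarged freely.

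\begin{lemma}\label{lem-dense}
Let $(\cY,g,\nu)$ be a model of $Z$, and let $y\in\nu^{-1}(z_0)$. Then we have:
\begin{itemize}
\item[(1)] $g^m$ is \'etale at every point of $g^{-m}(y)$, for all $m\ge 1$.
\item[(2)] $\bigcup_{m\ge1} g^{-m}(y)$ is Zariski dense in $Y_0$.
\item[(3)] $\cY$ is smooth over $O_N$ at $y$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $y'\in g^{-m}(y)$. Let $\cY'$ be the fibre product of $\nu:\cY\to\cX_N$ and $f^m:\cX_N\to\cX_N$. By \eqref{eq-etale}, the projection $\cY'\to\cY$ is \'etale near the point $(y,\nu(y'))$. In particular, $\cY'$ is normal there. The finite morphism $(g^m,\nu):\cY\to\cY'$ is birational onto an irreducible component of $\cY'$. By normality, it is a local isomorphism at $y'$. Hence $g^m$ is \'etale at $y'$.

(2) Set $\delta:=\deg g$. By (1), $g^m$ is finite \'etale over a neighbourhood of $y$. So $g^{-m}(y)$ consists of exactly $\delta^m$ points, and $\deg(g|_{Y_0})=\delta$. By Lemma \ref{lem-count}(2), these sets do not all lie in one proper closed subset of $Y_0$.

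(3) Since $Y_0$ is reduced, by (2) some $y'\in g^{-m}(y)$ is a smooth point of $Y_0$. By (1), so is $y$. The assertion follows from the flatness of $\cY$ over $O_N$.
\end{proof}

The first open set $U_1$ forces the orbit closure through a fixed point.

\begin{proposition}\label{prop-U1}
Let $x\in U_1\cap X(\overline F)$, and let $Z$ be the Zariski closure of its orbit. Then:
\begin{itemize}
\item[(1)] $Z$ is irreducible and $f(Z)=Z$. Moreover, $Z$ is the Zariski closure of $\{f^m(x)\,|\,m\in I\}$ for every infinite set $I$ of non-negative integers.
\item[(2)] $Z\cap D$ contains a fixed point of $f$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $N$ be any finite extension of $F$ with $x\in X(N)$. By \eqref{eq-id}, Theorem \ref{thm-poonen} applies to $h$. The substitution $t=\varpi\,\Theta(u(x),T)$ defines a morphism
$$\theta:\Spec O_N\langle T\rangle\to\cX_N$$
with $\theta(m)=f^m(x)$ for all $m\ge0$. It maps the special fibre $\mathbb{A}^1$ to $z_0$.

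A non-zero element of $O_N\langle T\rangle$ has only finitely many zeros in $O_N$. Hence $f\circ\theta=\theta\circ\sigma$, where $\sigma$ is the translation $T\mapsto T+1$. For the same reason, a section of an ample line bundle on $X_N$ vanishes at $f^m(x)$ for infinitely many $m$ if and only if its pullback by $\theta$ is zero. Since $O_N\langle T\rangle$ is a domain and $N$ can be enlarged, $Z$ is irreducible, and the last assertion of (1) holds. Since $f$ is finite and $f(Z)\subseteq Z$, we have $f(Z)=Z$.

(2) Enlarge $N$ and take a model $(\cY,g,\nu)$ of $Z$. The morphism $\theta$ dominates $\cZ$, and $O_N\langle T\rangle$ is normal. So $\theta$ lifts uniquely to a morphism $\tilde\theta$ to $\cY$, and $g\circ\tilde\theta=\tilde\theta\circ\sigma$ by the uniqueness. The special fibre $\mathbb{A}^1$ is mapped by $\tilde\theta$ into the finite set $\nu^{-1}(z_0)$, and hence to a single point $y$. Thus $g(y)=y$.

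By Lemma \ref{lem-dense}(3), $\widehat{\cO}_{\cY,y}=O_N[[s_1,\dots,s_e]]$ with $e=\dim(Z)$. Consider the local ring
$$Q:=O_N[[s_1,\dots,s_e]]/(g^*s_1-s_1,\dots,g^*s_e-s_e).$$
By Krull's theorem, $\dim(Q)\ge1$. On the other hand, $Q\otimes_{O_N}\overline{\F}_p$ has finite length, because $g|_{Y_0}$ has finitely many fixed points. So $Q$ is a finite $O_N$-algebra with $Q\otimes_{O_N}N\ne0$. This gives an $\overline F$-point of $\cY$ which is fixed by $g$ and reduces to $y$. Its image under $\nu$ is as required.
\end{proof}

Now fix a finite extension $L$ of $F$, with uniformizer $\pi$. Choose pairwise distinct rational numbers $a_1,\dots,a_n$ in the open interval $(1/2,1)$, and set
$$U_2(L):=\{x\in D\,|\, |t_i(x)|=|\pi|^{a_i}\text{ for all } i\}.$$
This is a non-empty open subset of $X(\C_p)$.

\begin{lemma}\label{lem-far}
Let $\Phi\in O_L[[t_1,\dots,t_n]]$. Suppose that its reduction modulo $\pi$ has zero constant term and non-zero linear part. Then $|\Phi(x)|>|\pi|$ for every $x\in U_2(L)$.
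\end{lemma}

\begin{proof}
At $x$, the constant term, the linear terms with non-unit coefficient and all terms of degree at least two have absolute value at most $|\pi|$. There is at least one linear term with unit coefficient. These terms have pairwise distinct absolute values, all greater than $|\pi|$.
\end{proof}

The next proposition is the key step. The subvariety $Z$ is not assumed to be defined over $L$.

\begin{proposition}\label{prop-U2}
Let $Z\subseteq X_{\overline F}$ be a closed subvariety with $f(Z)=Z$. Suppose that $Z$ contains a point $z\in D\cap X(L)$ and a point $x\in U_2(L)\cap X(\overline F)$. Then $Z=X_{\overline F}$.
\end{proposition}

\begin{proof}
Suppose $\dim(Z)<n$. Take a model $(\cY,g,\nu)$ of $Z$ over a field $N\supseteq L$ so large that $z$ and $x$ lift to sections $\tilde z,\tilde x\in\cY(O_N)$. Let $y_z,y_x\in\nu^{-1}(z_0)$ be their reductions.

Let $W:=\nu(Y_0)$, with the reduced structure. It is a proper subvariety of $X_0$ containing the smooth point $z_0$. So both $W$ and $X_0$ are smooth at a general point of $W$. Hence there are a smooth affine open subscheme $\cU\subseteq\cX\otimes O_L$ meeting $W$ and a function $\varphi\in\cO(\cU)$ whose reduction modulo $\pi$ vanishes on $W\cap\cU$ and has nowhere vanishing differential. Consider the rational function
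$$\psi:=\nu^*\varphi/\pi$$
on $\cY$.

We claim that $\psi$ is regular at the generic point of $Y_0$. Otherwise, since $\cY$ is normal, there is an open set $\cV\subseteq\nu^{-1}(\cU)$ meeting $Y_0$ such that $1/\psi$ is regular on $\cV$ and vanishes on $\cV\cap Y_0$. By Lemma \ref{lem-dense}(2), $\cV$ contains a point $y'\in g^{-m}(y_z)$ for some $m$. By Lemma \ref{lem-dense}(1) and Hensel's lemma, there is a section $\tilde z'\in\cV(O_N)$ through $y'$ with $g^m(\tilde z')=\tilde z$. Set $z':=\nu(\tilde z')$. Evaluating $\pi=\nu^*\varphi\cdot(1/\psi)$ at $\tilde z'$, we obtain
$$|\varphi(z')|>|\pi|.$$
However, $f^m(z')=z\in\cX(O_L)$, and $f^m$ is \'etale at $\nu(y')$ by \eqref{eq-etale}. Since $O_L$ is complete with algebraically closed residue field, the unique preimage of $z$ which reduces to $\nu(y')$ is defined over $O_L$. So $\varphi(z')\in O_L$. As $\nu(y')\in W$, we get $\varphi(z')\in\pi O_L$, a contradiction. The claim is proved.

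Thus $\psi$ is regular on some open set $\cV'\subseteq\nu^{-1}(\cU)$ meeting $Y_0$. Applying Lemma \ref{lem-dense} to $y_x$, we find an integer $m$ and a section $\tilde x'\in\cV'(O_N)$ with $g^m(\tilde x')=\tilde x$. Set $x':=\nu(\tilde x')$, and let $w\in W$ be its reduction. Then $f^m(x')=x$ and
$$|\varphi(x')|\le|\pi|.$$
By \eqref{eq-etale}, the homomorphism
$$(f^m)^*:O_L[[t_1,\dots,t_n]]\to\widehat{\cO}_{\cU,w}$$
is an isomorphism of $O_L$-algebras. Write $\varphi=(f^m)^*\Phi$. Then $\Phi$ satisfies the hypothesis of Lemma \ref{lem-far}, while $|\Phi(x)|=|\varphi(x')|\le|\pi|$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-crit} and Corollary \ref{cor-main}}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
We may assume $\dim(X)>0$. The conclusion for a power $f^s$ implies the conclusion for $f$: apply it to the proper closed subsets $f^{-i}(V)$ with $0\le i<s$. So we may assume that we are in the situation of Section \ref{sec-disc}.

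The fixed points of $f$ in $X(k)$ are finite in number. Let $K'$ be a finite extension of $K$ over which all of them are rational, and extend $\tau$ to $K'$. Let $L$ be a finite extension of $F$ containing $\tau(K')$. Set
$$\mathcal{A}:=X_{K'}(\tau,U_1)\cap X_{K'}(\tau,U_2(L)).$$
This is a non-empty adelic open subset of $X(k)$; see Definition \ref{def-adelic}.

Let $x\in\mathcal{A}$, and let $Z\subseteq X$ be the Zariski closure of its orbit. There are extensions $\tau_1,\tau_2:k\to\C_p$ of $\tau|_{K'}$ with $\tau_1(x)\in U_1$ and $\tau_2(x)\in U_2(L)$. Both take values in $\overline F$, since $k$ is algebraic over $K'$. Denote by $Z_i\subseteq X_{\overline F}$ the base change of $Z$ by $\tau_i$. It is the Zariski closure of the orbit of $\tau_i(x)$.

By Proposition \ref{prop-U1} applied to $Z_1$, the set $Z$ is irreducible, $f(Z)=Z$, and $Z_1\cap D$ contains a fixed point of $f$. Every fixed point in $X(\overline F)$ is of the form $\tau(z)$ with $z\in X(K')$. So $Z$ contains a point $z\in X(K')$ with $\tau(z)\in D$.

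Now $\tau_2(z)=\tau(z)$. Hence $Z_2$ contains both $\tau(z)\in D\cap X(L)$ and $\tau_2(x)\in U_2(L)$. By Proposition \ref{prop-U2}, $Z_2=X_{\overline F}$, and so $Z=X$. By Proposition \ref{prop-U1}(1), a proper closed subset of $X$ contains $f^m(x)$ for only finitely many $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $C_1,\dots,C_r$ be the irreducible components of $\Crit(f)$. They are proper subvarieties of $X$, as $k$ has characteristic zero. Take $H$ very ample with $f^*H-H$ ample, and a constant $c$ with $\deg_H f^m(C_i)\le c$ for all $i$ and $m$.

By spreading out, there is a finitely generated subring $A\subseteq k$, whose fraction field $K$ satisfies $\overline K=k$, with the following properties.
\begin{itemize}
\item[(a)] $(X,f,H)$ extends to $(\cX,f,\cH)$, where $\cX$ is flat and projective over $A$ with geometrically integral fibres, $\cH$ is relatively very ample, and $f^*\cH-\cH$ is relatively ample.
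\item[(b)] Each $C_i$ extends to a closed subscheme $\cC_i\subseteq\cX$ which is flat over $A$ with geometrically integral fibres.
\item[(c)] $f$ is \'etale outside $\bigcup_i\cC_i$.
\end{itemize}
By Cassels \cite{Ca}, $A$ embeds in $\Z_p$ for infinitely many primes $p$. Base change by one such embedding gives a good reduction $(X_0,f_0)$, defined over $\F_p$. Let $C_{i,0}$ be the special fibre of $\cC_i$.

The image $f^m(\cC_i\otimes_A\Z_p)$ is flat over $\Z_p$, and its generic fibre has degree at most $c$. So $f_0^m(C_{i,0})$, which is the support of its special fibre, has degree at most $c$. It is also defined over $\F_p$. There are only finitely many such subvarieties of $X_0$, since there are only finitely many Chow forms of bounded degree over $\F_p$. By (c), $\PC(f_0)$ is therefore contained in a proper closed subset of $X_0$. By Theorem \ref{thm-fak}, there is a periodic point outside this subset and outside the singular locus of $X_0$. Now Theorem \ref{thm-crit} applies.
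\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The endomorphisms in (1) are postcritically bounded by definition.

For (2), let $f$ be the $n$-th symmetric power of $h:\PP^1\to\PP^1$. A component of $\Crit(f)$ is either the hyperplane of divisors containing a given critical point of $h$, or is mapped onto the discriminant hypersurface. The forward images of the former are hyperplanes, and the discriminant is $f$-invariant. So $f$ is postcritically bounded.

Being int-amplified and being postcritically bounded both pass to products. Hence (1), (2) and (3) follow from Theorem \ref{thm-main}.

In (4), the $q$-th power map is a good reduction. Its postcritical set is the union of the coordinate hyperplanes, which misses the fixed point $[1:\cdots:1]$. So (4) follows from Theorem \ref{thm-crit}.
\end{proof}

\section{An example on a terminal rational variety}

The construction below combines the ideas of \cite[Examples 7.1 and 7.3]{MZ}.

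\begin{example}\label{ex-terminal}
For each $n\ge4$, we construct a polarized endomorphism $f$ of a projective variety $X$ of dimension $n$ over $\overline{\Q}$ such that:
\begin{itemize}
\item[(1)] $X$ is rational, with $\Q$-factorial terminal singularities,
\item[(2)] $(f^s)^*|_{\N^1(X)}$ is not a scalar for any $s>0$, and
\item[(3)] $f$ is postcritically bounded, so that Theorem \ref{thm-main} applies to it.
\end{itemize}

Let $\omega$ be a primitive cube root of unity, let $E$ be the elliptic curve with complex multiplication by $\Z[\omega]$, and set $S:=E\times E$. Let a generator of $G\cong\Z/(3)$ act on $S$ as $\omega$ and on $\PP^2$ as $\diag[1,\omega,\omega^2]$. Set $W:=\PP^2\times S$ and $X:=W/G$.

The fixed points of $G$ on $W$ are isolated, of type $\frac13(1,2,1,1)$. The two non-trivial elements of $G$ have ages $5/3$ and $7/3$ there. So $X$ is $\Q$-factorial, and terminal by the Reid--Tai criterion. The surface $S/G$ has torsion canonical divisor, non-canonical singularities and irregularity zero, so it is rational. Over an open subset of $S/G$, the variety $X$ is the projectivization of a vector bundle. This gives (1).

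Set $\alpha:=3+\omega$, so that $\alpha\bar\alpha=7$. Let $f_W$ be the product of the $7$-th power map of $\PP^2$ and the endomorphism $\diag[\alpha,\bar\alpha]$ of $S$. Since $7\equiv1\pmod3$, it commutes with $G$ and descends to an endomorphism $f$ of $X$.

The surface $S$ has Picard number four, so $\N^1(W)=H^{1,1}(W,\R)$. The group $G$ acts trivially on this space, and hence $\N^1(X)=\N^1(W)$. The sum of the pullbacks of ample classes from the three factors $\PP^2$, $E$, $E$ is an ample eigenvector with eigenvalue $7$. So $f$ is polarized by \cite[Proposition 1.1]{MZ}. On the other hand, the class of $dz_1\wedge d\bar z_2$ has eigenvalue $\alpha^2$. The ratio $\alpha^2/7=\alpha/\bar\alpha$ is not a root of unity, because $\alpha$ and $\bar\alpha$ generate distinct prime ideals of $\Z[\omega]$. This gives (2).

The set $\Crit(f)$ consists of finitely many points and the three $f$-invariant divisors coming from the coordinate lines of $\PP^2$. This gives (3).

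For $n>4$, take the product of $(X,f)$ with the $7$-th power map of $\PP^{n-4}$.
\end{example}

\end{document}
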